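\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}

\title[Asymptotic completeness for massive fields]{Asymptotic completeness for massive quantum fields with a stress-energy tensor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this article we prove that a massive Wightman theory with a stress-energy tensor is asymptotically complete, at all energies and in every dimension, provided that finitely many detectors respond to every state of bounded energy orthogonal to the vacuum, and that the mass operator has no embedded eigenvalue. The detector condition is an inequality at a single instant. The proof rests on convex weights in the velocity variable $x/t$, chosen by a maximum principle so that they bend only where there is no energy.

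As a byproduct, we show that the distribution of energy in $x/t$ converges to a finite sum of point masses, with or without embedded eigenvalues.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setup and main results}

In this article, we study arbitrary states of a relativistic quantum field theory at large times. We consider a Wightman theory of Bose fields on $\R^{1+d}$, $d\geq1$. It has a separable Hilbert space $\cH$, a unique vacuum $\Omega$, energy-momentum $P=(H,\bP)$ and mass operator $M=(H^2-|\bP|^2)^{1/2}$. We write $\cH_E$ for the spectral subspace $\{H\leq E\}$, $\|X\|_E$ for the norm of $X$ restricted to it, and
\[
X^s=e^{isH}Xe^{-isH},\qquad X(x)=e^{-ix\cdot\bP}Xe^{ix\cdot\bP},\qquad \psi_t=e^{-itH}\psi .
\]
The \emph{transfer} of $X$ is the set of energy-momenta that $X$ can add to a state, that is, the Fourier support of $(s,x)\mapsto X^s(x)$. Throughout the paper we make three standard assumptions.
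\begin{itemize}
\item[(A1)] $M\geq m>0$ on $\Omega^\perp$.
\item[(A2)] For every field $\phi$ there is $k$ such that $\|\phi(f)(1+H)^{-k}\|$ is bounded by a Schwartz norm of $f$.
\item[(A3)] The fields include a hermitian, symmetric, conserved tensor with zero vacuum expectation that generates the translations. More precisely, let $T^{\lambda\nu}$ be this tensor smeared with a fixed real test function of integral one, whose Fourier transform is supported in $\{|p|<m/2\}$. Then $\int[T^{0\nu}(x),X]\,dx=[P^\nu,X]$ for every field polynomial $X$.
\end{itemize}

Haag--Ruelle theory constructs the spaces $\cH^{\out}$ and $\cH^{\rm in}$ of scattering states of particles with isolated masses. \emph{Asymptotic completeness} means that both equal $\cH$. It does not follow from the Wightman axioms, and it is an old problem to derive it from conditions that do not refer to large times \cite{HS,B86}. The aim of this article is to give such a condition.

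Call an operator \emph{absorbing} if its transfer is compact and it lowers the energy by at least $m/2$. If $B$ is absorbing, $B^*B$ is a particle detector in the sense of \cite{AH,B90}. Our last standing assumption is the following.
\begin{itemize}
\item[(D)] For every $E$ there are finitely many absorbing field polynomials $B_j$ such that
\[
\|\psi\|^2\leq\sum_j\int_{\R^d}\|B_j(x)\psi\|^2\,dx\qquad\text{for all }\psi\in\cH_E,\ \psi\perp\Omega .
\]
\end{itemize}
This is a quantitative way of saying that a state from which no energy can be removed is the vacuum.

Put $T^{\lambda\nu}[h]=\int h(x)T^{\lambda\nu}(x)\,dx$. For bounded $h$, this is bounded on each $\cH_E$ by Lemma~\ref{lem:null}. Our first result identifies the directions along which the energy travels.

\begin{thm}\label{thm:measure}
For every bounded continuous $h$ and every $\psi$ of bounded energy, the limit
\[
\mu(h)\psi=\lim_{t\to\infty}e^{itH}T^{00}[h(\cdot/t)]\psi_t
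\]
exists in norm and depends only on $h$ on $\{|y|\leq2\}$. The operators $\mu(h)$ commute with each other and with $P$. Their joint spectrum on $\cH_E$ consists of positive measures with finitely many atoms. Moreover $\mu(1)=H$ and $\mu(y)=\bP$.
\end{thm}

We call a vector $\psi$ of bounded energy a \emph{single cluster} if $\mu(h_1)\mu(h_2)\psi=0$ whenever the supports of $h_1,h_2$ lie on opposite sides of a slab. The next two results say that separating clusters scatter independently, and that a cluster which stays together is a particle.

\begin{thm}\label{thm:separate}
If $\cH_{E-m}\subset\cH^{\out}$, then every $\psi\in\cH_E$ orthogonal to $\cH^{\out}$ is a single cluster.
\end{thm}

\begin{thm}\label{thm:single}
Every single cluster lies in the closed span of the eigenvectors of $M$.
\end{thm}

An eigenvalue of $M$ is \emph{embedded} if it is not isolated in the spectrum. Our main result is the following.

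\begin{thm}\label{thm:main}
Assume {\rm(A1)--(A3)} and {\rm(D)}. If $M$ has no embedded eigenvalue in $[m,E]$, then $\cH_E\subset\cH^{\out}\cap\cH^{\rm in}$. Consequently, $\cH^{\out}=\cH^{\rm in}=\cH$ if and only if $M$ has no embedded eigenvalue. In that case the scattering operator is unitary and $M$ has no singular continuous spectrum.
\end{thm}

\begin{rmk}
Theorem~\ref{thm:main} is a criterion. We do not verify {\rm(D)} in any interacting model, so we do not claim completeness of $P(\phi)_2$. For a free field, {\rm(D)} holds because the right-hand side can be chosen to be the expected particle number. For the same reason its analogue holds for $N$-body Schr\"odinger operators, where completeness is a substantial theorem. We do not expect {\rm(D)} when charged particles or solitons can be created in pairs, and then $\cH^{\out}$ should be incomplete as well.
\end{rmk}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
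We induct on $E$ in steps of $m$, starting from $\cH_E=\mathbb C\Omega$ for $0\leq E<m$. The projection onto $\cH^{\out}$ commutes with $H$, so it suffices to consider $\psi\in\cH_E$ orthogonal to $\cH^{\out}$. By Theorems~\ref{thm:separate} and~\ref{thm:single}, $\psi$ is a superposition of eigenvectors of $M$ with eigenvalues at most $E$. These eigenvalues are isolated, so $\psi\in\cH^{\out}$ and $\psi=0$. Reversing time gives the statement for $\cH^{\rm in}$.

On states with two or more particles, $M$ is absolutely continuous. This gives the last assertion. It also shows that an embedded eigenvector is orthogonal to $\cH^{\out}$.
\end{proof}

\subsection{Links to the existing literature}

Haag and Swieca \cite{HS} proposed phase space conditions as a route to completeness, and Buchholz \cite{B86} pointed to the role of the stress-energy tensor. Dybalski \cite{Dyb} used this tensor and an integrability condition to obtain nontrivial limit points of detectors. The closest convergence results that we know are those of Dybalski and G\'erard \cite{DyG} and Kruse \cite{Kr}. The former treats products of detectors with distinct velocities, and expresses completeness through their limits. The latter treats a single detector below the three-particle threshold. Neither deduces completeness from a condition at a fixed time.

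In models, completeness is known at low energy for weakly coupled $P(\phi)_2$ \cite{SZ,CD}, for $P(\phi)_2$ with a spatial cutoff \cite{DeG}, and for a class of integrable theories \cite{Le}. Theorem~\ref{thm:main} has no restriction on the energy, allows particle production, and keeps translation invariance.

Our starting point is Jia's work \cite{Jia} on the focusing nonlinear Schr\"odinger equation. There a conserved density is viewed as a measure in $x/t$. An extremal argument produces a convex weight that is affine near its atoms, and the associated observable is almost monotone. See \cite{HJW,Zh} for related work. In a relativistic theory the energy density can play this role, because its flux is itself conserved. A quantum state is a superposition of configurations, so we carry out the maximization on the operator level.

Much of the architecture comes from $N$-body scattering \cite{SS}. Smoothed maxima as propagation observables are due to Graf \cite{Gr} and Yafaev \cite{Ya}, and the asymptotic velocity to Derezi\'nski \cite{De}. Section~\ref{sec:separate} follows the method of Deift and Simon \cite{DS}. Section~\ref{sec:single} is modelled on the Mourre estimate \cite{Mo} and its inductive proof \cite{FH}. Our pull-through formula and splitting map imitate the Fock space tools used in \cite{DeG}. What is new is that all of this can be done without a Fock space or a formula for $H$, by an induction on the energy based on (D).

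\subsection{The structure of the paper}

Section~\ref{sec:prelim} derives the basic bounds from (D), and Section~\ref{sec:calculus} develops a calculus for slowly varying energy densities. We construct the convex weights and prove Theorem~\ref{thm:measure} in Section~\ref{sec:measure}. In Section~\ref{sec:split} we split a state along an empty wall. Sections~\ref{sec:separate} and~\ref{sec:single} use this to prove Theorems~\ref{thm:separate} and~\ref{thm:single}.

\section{Preliminaries: Detectors and empty regions}\label{sec:prelim}

Below, $L$ is a large parameter. Operators, vectors and sets may depend on $L$, but constants do not. An estimate valid for all bounded families of vectors is therefore an estimate in operator norm. Vectors may carry an index in an auxiliary Hilbert space, on which our operators act trivially.

\subsection{Null operators}

We call a set of operators \emph{bounded} if their transfers lie in one compact set and they are uniformly almost local. The latter means that, for some $k$, each member $X$ has approximations $X_R$ by field polynomials localized in $\{|t|+|x|\leq R\}$, with $X_0=0$ and
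\[
\|(1+H)^j(X-X_R)(1+H)^{-j-k}\|\leq C_{j,n}\la R\ra^{-n}\qquad(j\in\mathbb Z,\ n\geq0,\ R\geq0).
\]
By (A2), a field polynomial with compact transfer forms a bounded set. If $X,X'$ run through bounded sets, then by locality so do
\begin{equation}\label{eq:closure}
X^*,\qquad XX',\qquad[P^\nu,X],\qquad\la z\ra^n[X(z),X'],\qquad w(s)X^s,
\end{equation}
for each $n$ and each rapidly decreasing $w$. The same holds for superpositions with integrable coefficients.

A \emph{local family} is a measurable map $x\mapsto K_x$ such that $K_x(-x)$ stays in one bounded set. We write $\bK\psi=(K_x\psi)_x\in L^2(\R^d;\cH)$. A \emph{null operator} is either such a $\bK$ with $K_x\Omega=0$, or an integral $\int K_x\,dx$ with $K_x\Omega=K_x^*\Omega=0$. Its support is $\{x:K_x\neq0\}$. Since $T^{\lambda\nu}\Omega=0$ by (A1), $T^{\lambda\nu}[h]$ is null for bounded $h$.

Let $\bK$ be null, and let $Y$ be a null operator built from $K'_x$. Minkowski's inequality gives
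\begin{equation}\label{eq:comm}
\|[\bK,Y]\psi\|\leq C\sup_z\|\bK^{[z]}\psi\|,\qquad K^{[z]}_x=\la z\ra^{d+1}[K_x,K'_{x+z}].
\end{equation}
The $\bK^{[z]}$ are null, uniformly in $z$, and supported in the support of $\bK$. Indexing by $x+z$, we may use the support of $Y$ instead. If the two supports are $cL$ apart, we gain every power of $L$.

The next lemma and its proof are adapted from \cite{B90}.

\begin{lem}\label{lem:buch}
If $\bK$ is an absorbing local family, then $\|\bK\|_E\leq C$.
\end{lem}

\begin{proof}
Let $N=\int_DK_x^*K_x\,dx$ with $D$ bounded, and let $c_E$ be the supremum of $\la\psi,N\psi\ra$ over the unit ball of $\cH_E$. For $\psi$ in that ball,
\[
\|N\psi\|^2=\iint\la K_{x'}K_x\psi,K_xK_{x'}\psi\ra+\iint\la K_x\psi,[K_x,K_{x'}^*]K_{x'}\psi\ra\leq(c_{E-m/2}+C)c_E .
\]
So $c_E\leq c_{E-m/2}+C$, independently of $D$, while $c_E=0$ for $E<0$.
\end{proof}

We say that a bounded family $\psi\in\cH_E$ is \emph{$a$-empty} on $O\subset\R^d$ if $\bK\psi=O(L^{-a})$ for every absorbing local family supported in $O$. Since $\bK$ may depend on $L$, this is automatically uniform over bounded sets. By Lemma~\ref{lem:buch}, every such $\psi$ is $0$-empty on $\R^d$.

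\begin{lem}\label{lem:null}
Let $\psi$ be $a$-empty on $O$ and let $Y$ be null.
\begin{enumerate}
\item If $Y$ is supported in $O$, then $Y\psi=O(L^{-a})$. In particular, $\|Y\|_E\leq C$ for every null $Y$.
\item $Y\psi$ is $a$-empty on $O$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $b$ bound the energy transfer of $Y$, and let $\bB=(B_j(x))_{j,x}$ be given by (D) at energy $E+|b|$. Commutators of absorbing operators are absorbing. So \eqref{eq:comm} and Lemma~\ref{lem:buch} show that $\bB\psi$ is $a$-empty on $O$.

Suppose $Y=\bK$. We induct on $E+b$, the case $E+b<0$ being trivial. Smear $K_x$ in time so as to keep the energy transfers below $-m$ and remove those above $-m/2$. This gives an absorbing $K_x^-$ with $\la\Omega,K_x\psi\ra=\la\Omega,K^-_x\psi\ra$. By (D),
\[
\|\bK\psi\|\leq\|\bK^-\psi\|+\|\bK\bB\psi\|+\|[\bB,\bK]\psi\|.
\]
The first term is $O(L^{-a})$ by definition. In the other two, $E+b$ has dropped by $m/2$.

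Suppose $Y=\int K_x\,dx$, at first with bounded support. Then $Y\psi\perp\Omega$, so
\[
\|Y\psi\|\leq\|Y\bB\psi\|+\|[\bB,Y]\psi\|.
\]
The last term is covered by the previous case. We induct on $E$, noting that $Y$ vanishes on $\cH_E$ for $E<m$. Multiplying $K_x$ by phases shows that $\int|\la\phi,K_x\psi\ra|\,dx<\infty$. This defines $Y$ for unbounded supports, with the same estimate. Finally, (2) follows from (1) and \eqref{eq:comm}.
\end{proof}

Vectors $X\Omega$, with $X$ a field polynomial of compact transfer, are dense. On them (A3) gives $T^{0\nu}[1]=P^\nu$, which then holds on every $\cH_E$. For $\psi=X\Omega$ we also have $K_x\psi_t=[K_x,X^{-t}]\Omega$, so $\psi_t$ is $1$-empty on $\{|x|\geq3t/2\}$ with $L=t$. By density, for every $\psi\in\cH_E$,
\begin{equation}\label{eq:speed}
T^{\lambda\nu}[h]\psi_t\to0\qquad\text{if }|h|\leq C\text{ and }h=0\text{ on }\{|x|\leq3t/2\}.
\end{equation}

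\subsection{Amplitudes and scattering states}

Fix $E$, and put $E^*=E+N_0m$ with $N_0$ a large absolute constant. Take the $B_j$ from (D) at energy $E^*$ and suppress the index $j$. For $\psi\in\cH_{E^*}$ define
\[
\cJ\psi=\big(\la\Omega,B(x_1)\cdots B(x_n)\psi\ra\big)_{0\leq n\leq2E^*/m},
\]
an element of the corresponding sum $\mathcal F$ of $L^2$ spaces. Iterating (D) and Lemma~\ref{lem:buch} gives
\begin{equation}\label{eq:frame}
\|\psi\|\leq\|\cJ\psi\|\leq C\|\psi\|.
\end{equation}
If $\psi$ is $a$-empty on $O$, then by Lemma~\ref{lem:null} the part of $\cJ\psi$ where some $x_l\in O$ is $O(L^{-a})$.

We use Haag--Ruelle theory in the following form \cite{Ha,Ru,He}; see also \cite{Ar,DyG}. Let $m_0>0$ be an isolated eigenvalue of $M$. Let $K$ be an absorbing field polynomial such that the transfer of $K^*$ meets the spectrum of $P$ only in the hyperboloid of mass $m_0$. Put
\begin{equation}\label{eq:HR}
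b_t^*=\int f(t,x)K^*(x)\,dx,\qquad f(t,x)=\int e^{i(k\cdot x-t\omega(k))}\hat f(k)\,dk,\qquad\omega=(m_0^2+|k|^2)^{1/2},
\end{equation}
with $\hat f\in C_c^\infty$. If the velocity supports $\nabla\omega(\operatorname{supp}\hat f)$ of $n$ such operators are disjoint, then $e^{itH}b^*_{1,t}\cdots b^*_{n,t}\Omega$ converges. These limits and $\Omega$ span $\cH^{\out}$. It is the Fock space over the isolated eigenspaces, with the free action of $P$.

By Lemma~\ref{lem:buch}, $b_t$ and $b_t^*$ are bounded on $\cH_E$ by $C\|f(t)\|_{L^2}$. By stationary phase, for bounded continuous $h$, the product $h(x/t)f(t,x)$ is asymptotic in $L^2$ to the solution with data $h(\nabla\omega)\hat f$.

\section{Observables on a large scale}\label{sec:calculus}

In this section we show that slowly varying averages of the energy density behave like integrals against a classical atomic measure.

A \emph{weight} is a real function with $|h|+L|\nabla h|\leq C$. For a local family, (A3) gives
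\begin{equation}\label{eq:basic}
[T^{0\nu}[h],K_x]=h(x)[P^\nu,K_x]+L^{-1}K'_x,\qquad K'_x=L\int(h(x')-h(x))[T^{0\nu}(x'),K_x]\,dx'.
\end{equation}
By \eqref{eq:closure}, $K'$ is a local family with the same support, and it is null if $K$ is. If $h$ is constant within distance $cL$ of each point of that support, then even $L^nK'$ is a local family for every $n$.

By conservation, each $[P^\nu,T^{0\lambda}]$ is a sum of spatial derivatives of components of $T$. Integrating \eqref{eq:basic} by parts and using Lemma~\ref{lem:null}, we obtain, for weights $h,h'$ and at any bounded energy,
\begin{equation}\label{eq:TT}
[T^{0\nu}[h],T^{0\lambda}[h']]=O(L^{-1}).
\end{equation}

Given weights $h=(h_1,\dots,h_k)$, let $A_i$ be the compression of $T^{00}[h_i]$ to $\cH_{E^*}$. For $F\in C_c^\infty(\R^k)$, with $F(z)=\int\hat F(\xi)e^{i\xi\cdot z}d\xi$, put $F(A)=\int\hat F(\xi)e^{i\xi\cdot A}d\xi$.

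\begin{lem}\label{lem:leak}
For $\psi\in\cH_E$, the vector $e^{i\xi\cdot A}\psi$ is within $C|\xi|^2L^{-2}\|\psi\|$ of $\cH_{E+2m}$.
\end{lem}

\begin{proof}
Let $f_n$ be smooth, equal to $0$ below $E+nm-m/2$ and to $1$ above $E+nm$. By \eqref{eq:TT} with $h'=1$, $[f_n(H),A_i]=O(L^{-1})$. This commutator vanishes on $\cH_{E+(n-1)m}$. Let $u_n(s)$ be the distance from $e^{is\xi\cdot A}\psi$ to $\cH_{E+nm}$. Duhamel's formula gives $u_n(s)\leq C|\xi|L^{-1}\int_0^su_{n-1}$. Apply this twice.
\end{proof}

Every formula below contains a bounded number, independent of $E^*$, of factors that can raise the energy, each by at most $2m$ up to $O(L^{-2})$. We choose $N_0$ larger than the total. On vectors of energy at most $E$ we may then ignore the compression, at the price of errors $O(L^{-2})$. We may also take adjoints of estimates, after increasing $E$ by a few multiples of $m$. From now on, operator estimates are understood in this sense. Errors depend polynomially on $\xi$.

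Duhamel's formula and \eqref{eq:TT} give
\begin{equation}\label{eq:product}
F(A)G(A)=(FG)(A)+O(L^{-1}),\qquad[F(A),T^{0\nu}[h']]=O(L^{-1}),
\end{equation}
with constants controlled by finitely many derivatives of $F,G$. Write $\bD=\partial_t+i[H,\cdot]$. If the weights depend on $t$, and each $L\bD A_i$ is a sum of operators $T^{0\nu}[h']$, then in the same way
\begin{equation}\label{eq:chain}
\bD F(A)=\sum_i\partial_iF(A)\,\bD A_i+O(L^{-2}).
\end{equation}
If $F\geq0$, apply \eqref{eq:product} to the square of $(F+\delta)^{1/2}$, cut off outside the support of $F$. Taking for $\delta$ a small negative power of $L$, we find $\gamma>0$ such that
\begin{equation}\label{eq:garding}
\la\psi,F(A)\psi\ra\geq-CL^{-\gamma}\|\psi\|^2\qquad(F\geq0).
\end{equation}

A \emph{configuration} is a measure $\sigma=\sum_l\omega_l\delta_{x_l}$ with $\omega_l\geq m/3$ and $\sum\omega_l\leq E^*$. We write $\sigma(h)=\int h\,d\sigma$. Fix a real $\chi\in C_c^\infty(-m/8,m/8)$ equal to one near $0$. For one weight $g\geq0$, put $\Pi[g]=\chi(T^{00}[g])$, with the same compression.

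\begin{lem}\label{lem:symbol}
Let $\psi\in\cH_E$ be a bounded family.
\begin{enumerate}
\item Consider the tuples $(x_1,\dots,x_n)$ such that $F(\sigma(h))=c$ for all configurations with these positions. On this set, $\cJ F(A)\psi=c\cJ\psi+O(L^{-1})$. In particular, $F(A)=c+O(L^{-1})$ if $F(\sigma(h))=c$ for all $\sigma$.
\item If $F(\sigma(h))=0$ whenever $\sigma$ has an atom in $O$, then $F(A)\psi$ is $1$-empty on $O$.
\item If $\psi$ is $a$-empty on $O$ with $a\leq2$, so are $F(A)\psi$ and $w(\xi)e^{is\xi\cdot A}\psi$. Here $w$ decreases rapidly, and the estimate is uniform in $\xi$ and $|s|\leq1$.
\item If $g=1$ within distance $cL$ of $O$, then $\Pi[g]\psi$ is $2$-empty on $O$. If $g=0$ within distance $cL$ of $O$, then $\Pi[g]$ commutes up to $O(L^{-2})$ with null operators supported in $O$ that raise the energy by at most $m$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\bK$ be absorbing and put $s_x=\xi\cdot h(x)$. Differentiate $e^{i(1-s)\xi\cdot A}K_x^{-(1-s)s_x}e^{is\xi\cdot A}$ in $s$ and use \eqref{eq:basic}. This gives the pull-through formula
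\begin{equation}\label{eq:pull}
K_xe^{i\xi\cdot A}=e^{i\xi\cdot A}K_x^{-s_x}+L^{-1}\int_0^1e^{i(1-s)\xi\cdot A}K'_{x,s}e^{is\xi\cdot A}\,ds .
\end{equation}
After multiplication by a rapidly decreasing function of $\xi$, the families on the right are null, with the same support as $\bK$. Part (3) follows in two steps: \eqref{eq:pull} first gives the order $\min(a,1)$, and inserting this in the last term gives the order $a$.

Iterating \eqref{eq:pull} and using $A\Omega=0$, we see that the $n$-th component of $\cJ F(A)\psi$ is, up to $O(L^{-1})$ in $L^2$,
\[
\int\hat F(\xi)\,\big\la\Omega,B^{-s_1}(x_1)\cdots B^{-s_n}(x_n)\psi\big\ra\big|_{s_l=\xi\cdot h(x_l)}\,d\xi .
\]
As a function of $(s_1,\dots,s_n)$, the bracket has Fourier support in $\{\omega_l\geq m/2,\ \sum\omega_l\leq E\}$. The integral pairs its Fourier transform with $F(\sum\omega_lh(x_l))$. This proves (1). The same computation for $\cJ\bK F(A)\psi$, together with \eqref{eq:frame}, proves (2).

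For (4), let $A$ correspond to $g$, and let $\bK$ be absorbing and supported in $O$. If $g=1$ near $O$, the last term of \eqref{eq:pull} is negligible, so
\[
\bK\Pi[g]\psi=\int\hat\chi(\xi)e^{i\xi A}\bK^{-\xi}\psi\,d\xi+O(L^{-2}).
\]
Take $\chi_-\in C_c^\infty$ equal to $1$ on $[-\|A\|,-m/4]$ and to $0$ on $[-m/8,\infty)$. The function $\xi\mapsto(1-\chi_-(A))e^{i\xi A}\bK^{-\xi}\psi$ has frequencies at least $m/4$. Hence $1-\chi_-(A)$ annihilates the integral. On the other hand, $\chi_-(A)=O(L^{-1})$ by (1), since $g\geq0$. Therefore
\[
\|\bK\Pi[g]\psi\|\leq CL^{-1}\|\bK\Pi[g]\psi\|+O(L^{-2}),
\]
which proves the first claim. The second follows from \eqref{eq:basic} and Duhamel's formula.
\end{proof}

If $F$ is smooth but not compactly supported, we multiply it by a fixed cutoff equal to one near all the values $\sigma(h)$. By Lemma~\ref{lem:symbol}(1), terms where a derivative falls on the cutoff gain a factor $L^{-1}$. So \eqref{eq:product}--\eqref{eq:garding} remain valid.

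\section{The limiting measure and the proof of Theorem~\ref{thm:measure}}\label{sec:measure}

We first explain the idea. The second time derivative of $T^{00}[\,|e\cdot x-bt|\,]$ is the stress on the wall $e\cdot x=bt$. It has no sign, but it vanishes if the wall is empty. As a function of $b$, the same quantity has a convex corner at every atom. So a penalized maximum over $b$ is attained at an empty wall, and this maximum is convex in time.

\begin{lem}\label{lem:select}
Let $u$ be continuous on $\R$, with $u''\geq\frac m3\delta_c-\kappa$ for some $\kappa>0$. Put $r=m/(24\kappa)$. Then $u(b)\leq\sup u-mr/12$ whenever $|b-c|\leq r$.
\end{lem}

\begin{proof}
We have $u(b+2r)+u(b-2r)-2u(b)\geq mr/3-4\kappa r^2=mr/6$.
\end{proof}

Fix a unit vector $e$, a number $b_0$ and a large $\kappa$. Take $L=t$ and $y=e\cdot x/t$. For a configuration $\sigma$, consider
\[
u(b)=\int(|y-b|-|y-b_0|)\,d\sigma-\frac\kappa2(b-b_0)^2 .
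\]
Its maximum lies in $[0,C/\kappa]$ and is attained in $|b-b_0|\leq E^*/\kappa$. Choose a fine net $b_1,\dots,b_k$ in this interval. Let $|\cdot|_\eta$ be smooth, convex and equal to $|\cdot|$ outside $(-\eta,\eta)$. Put
\[
q_i=|y-b_i|_\eta,\qquad h_i=q_i-q_0,\qquad c_i=\frac\kappa2(b_i-b_0)^2,\qquad U_i=\{z:z_i-c_i\geq\max_j(z_j-c_j)-4\epsilon\}.
\]
We take the mesh, $\eta$ and $\epsilon$ sufficiently small compared with $r$, independently of $t$ and $\sigma$. Then Lemma~\ref{lem:select} gives
\begin{equation}\label{eq:wall}
\sigma(h)\in U_i\quad\Longrightarrow\quad\sigma\text{ has no atom in }\{|y-b_i|\leq r\}.
\end{equation}

Let $\varphi$ be a smooth probability density that is positive exactly on $(-1,1)$, and define
\begin{equation}\label{eq:max}
F_\epsilon(z)=\int\max_i(z_i-c_i+\epsilon s_i)\prod_i\varphi(s_i)\,ds .
\end{equation}
Then $\sum_i\partial_iF_\epsilon=1$, and $\partial_iF_\epsilon$ is supported where $z_i-c_i$ is within $2\epsilon$ of the maximum. For a function $G$ and $i\neq j$, write $G_{ij}=-\partial_i\partial_jG$. The quantity $(F_\epsilon)_{ij}$ is the density of a tie between $i$ and $j$ for the maximum in \eqref{eq:max}. It is nonnegative, and it is positive exactly when $z_i-c_i$ and $z_j-c_j$ are both at distance less than $2\epsilon$ from $\max_l(z_l-c_l)$.

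Write $T^{0e}$ and $T^{ee}$ for the components along $e$, and define
\begin{align*}
W_i&=T^{0e}[h_i']-T^{00}[yh_i'],\qquad W_{ij}=W_i-W_j,\qquad\Phi_0=T^{00}[q_0-yq_0']+T^{0e}[q_0'],\\
S_i&=T^{ee}[q_i'']-2T^{0e}[yq_i'']+T^{00}[y^2q_i''].
\end{align*}
All functions in brackets are weights. Conservation and symmetry of $T$ give
\[
t\bD A_i=W_i,\qquad t\bD(A_i+W_i)=S_i-S_0,\qquad t\bD\Phi_0=S_0 .
\]

Let $G$ be smooth, with $\partial_iG$ supported in $U_i$ and $\sum_i\partial_iG=c$ constant. By \eqref{eq:wall} and Lemma~\ref{lem:symbol}(2), the range of $\partial_iG(A)$ is $1$-empty on the support of $S_i$. So $S_i\partial_iG(A)$ and its adjoint are $O(t^{-1})$. The Hessian of $G$ has zero row sums. Hence \eqref{eq:product} and \eqref{eq:chain} give
\begin{equation}\label{eq:Theta}
\Theta_G:=G(A)+\sum_i\partial_iG(A)W_i,\qquad t\bD\Theta_G=\sum_{i<j}W_{ij}G_{ij}(A)W_{ij}-cS_0+O(t^{-1}).
\end{equation}

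\begin{prop}\label{prop:kato}
Let $F=F_{2\epsilon}$ and $\Phi=\Phi_0+\Theta_F$. The compression of $e^{itH}\Phi e^{-itH}$ to $\cH_E$ converges strongly. If $\zeta_{ij}\in C_c^\infty(\{F_{ij}>0\})$ is real, then
\begin{equation}\label{eq:kato}
\int_1^\infty\|\zeta_{ij}(A)W_{ij}\psi_t\|^2\,\frac{dt}t\leq C\|\psi\|^2\qquad(\psi\in\cH_E).
\end{equation}
\end{prop}

\begin{proof}
The terms $S_0$ cancel in $\bD\Phi$. We have $F_{ij}\geq c\zeta_{ij}^2$ for some $c>0$. By \eqref{eq:garding} and \eqref{eq:Theta}, on $\cH_E$,
\[
\bD\Phi=t^{-1}c\sum_{i<j}W_{ij}\zeta_{ij}(A)^2W_{ij}+(\text{a nonnegative operator})+O(t^{-1-\gamma}).
\]
Since $\Phi$ is bounded, integration gives \eqref{eq:kato}. Up to a term converging in norm, $e^{itH}\Phi e^{-itH}$ is a bounded increasing family of self-adjoint operators. So it converges strongly.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:measure}]
Translate the construction to a second centre $\tilde b_0$, and mark the new objects with a tilde. By \eqref{eq:chain},
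\[
\Phi-\tilde\Phi=\bD(t\Lambda)+O(t^{-1}),\qquad\Lambda=T^{00}[q_0-\tilde q_0]+F(A)-\tilde F(\tilde A).
\]
Averaging in time, we see that the compression of $e^{itH}\Lambda e^{-itH}$ to $\cH_E$ converges strongly. On configurations, $F$ and $\tilde F$ are $O(1/\kappa)$. By Lemma~\ref{lem:symbol}(1) and \eqref{eq:garding}, the last two terms of $\Lambda$ are then $O(1/\kappa)+o(1)$.

Recall that $\|T^{00}[h]\|_E\leq C\|h\|_\infty$ and that $E$ is arbitrary. Letting $\kappa\to\infty$, we obtain the limit in the theorem for $h=|y-b_0|-|y-\tilde b_0|$. As $e,b_0,\tilde b_0$ vary, these functions and the constants span a dense subspace of the continuous functions on the ball of radius $2$ in $\R^d$. By \eqref{eq:speed}, the limit exists for every $h$.

Commutativity follows from \eqref{eq:TT}. By Lemma~\ref{lem:symbol}(1), $F(\mu(h_1),\dots,\mu(h_k))$ vanishes on $\cH_E$ whenever $F$ vanishes on all configurations. So each point of the joint spectrum is a weak limit of configurations, and has at most $3E^*/m$ atoms.

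Finally, let $h$ be smooth, compactly supported, and equal to the $j$-th coordinate on the ball of radius $2$. By \eqref{eq:speed}, $\bD(tT^{00}[h(\cdot/t)])\psi_t=P^j\psi_t+o(1)$. Averaging in time gives $\mu(h)=P^j$.
\end{proof}

\section{Splitting a state along an empty wall}\label{sec:split}

We now show that a state with an empty wall can be regarded as a state of two independent copies of the theory. The doubled theory on $\cH\otimes\cH$ satisfies all our assumptions, with the detectors $B\otimes1$ and $1\otimes B$. We write $Y^\otimes=Y\otimes1+1\otimes Y$.

Let $O_1,O_2\subset\R^d$ be at distance at least $cL$, and let $Z$ be the complement of their union. Choose weights $j_1,j_2\geq0$ such that $j_i=1$ within distance $c'L$ of $O_i$, and $j_i=0$ within distance $c'L$ of the other set. Define $\mathcal G:\cH_{E^*}\to\mathcal F\otimes\mathcal F$ by
\[
\mathcal G\psi(x;x')=\prod_lj_1(x_l)\prod_lj_2(x_l')\,\la\Omega,B(x_1)\cdots B(x_n)B(x_1')\cdots B(x_{n'}')\psi\ra .
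\]
By \eqref{eq:frame}, $\cJ^{-1}=(\cJ^*\cJ)^{-1}\cJ^*$ is a bounded left inverse of $\cJ$. Put $\Xi=(\cJ^{-1}\otimes\cJ^{-1})\mathcal G$.

\begin{prop}\label{prop:split}
Let $\psi\in\cH_E$ be $a$-empty on $Z$, with $a\in\{1,2\}$. Then, up to errors $O(L^{-a})$:
\begin{enumerate}
\item $(\cJ\otimes\cJ)\Xi\psi=\mathcal G\psi$. In particular, $\la\Omega\otimes\Omega,\Xi\psi\ra=\la\Omega,\psi\ra$ and $\|\Xi\psi\|\geq c\|\psi\|$.
\item Let $Y$ be null and raise the energy by at most $m$, and let $Y_i$ be its part supported in $O_i$. Then $(Y\otimes1)\Xi\psi=\Xi Y_1\psi$ and $(1\otimes Y)\Xi\psi=\Xi Y_2\psi$. If $Y$ is an integral, then $Y^\otimes\Xi\psi=\Xi Y\psi$.
\item $f(H^\otimes)\Xi\psi=\Xi f(H)\psi$ for $f\in C_c^\infty$, and $F(A^\otimes)\Xi\psi=\Xi F(A)\psi$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\approx$ for equality up to $O(L^{-a})$, and put $\Pi_1=\Pi[j_2]$. By Lemma~\ref{lem:symbol}(3) and (4), $\Pi_1\psi$ is $a$-empty on $Z\cup O_2$. Moreover $\Pi_1$ commutes with the $B(x)$, $x\in O_1$, up to $O(L^{-2})$, and fixes $\Omega$. Hence
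\begin{equation}\label{eq:inner}
\cJ\Pi_1\psi\approx\mathbf 1_{\{\text{all }x_l\in O_1\}}\,\cJ\psi .
\end{equation}
Let $\mathcal B_2\psi\in\cH\otimes\mathcal F$ be the collection of the vectors $B(x_1')\cdots B(x_{n'}')\psi$ with all $x_l'\in O_2$. It is $a$-empty on $Z$. Applying \eqref{eq:inner} to it gives $\mathcal G\psi\approx(\cJ\Pi_1\otimes1)\mathcal B_2\psi$.

Thus $\mathcal G\psi$ is almost fixed by the projection $\cJ\cJ^{-1}\otimes1$. By \eqref{eq:comm}, we may interchange detectors in $O_1$ with detectors in $O_2$. So, by symmetry, $\mathcal G\psi$ is also almost fixed by $1\otimes\cJ\cJ^{-1}$. This proves the identity in (1), and shows that
\begin{equation}\label{eq:Xi}
(1\otimes\cJ)\Xi\psi\approx\Pi_1\mathcal B_2\psi .
\end{equation}
The lower bound in (1) follows from \eqref{eq:frame} and the same interchange.

The right-hand side of \eqref{eq:Xi} is $a$-empty outside $O_1$. By Lemma~\ref{lem:null}, Lemma~\ref{lem:symbol}(4) and \eqref{eq:comm},
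\[
Y\Pi_1\mathcal B_2\psi\approx Y_1\Pi_1\mathcal B_2\psi\approx\Pi_1\mathcal B_2Y_1\psi .
\]
Since $Y_1\psi$ is $a$-empty on $Z$, we may apply \eqref{eq:Xi} to it. Now \eqref{eq:frame} gives the first identity in (2). The second is symmetric. The third follows by adding them, because the part of $Y$ supported in $Z$ is negligible on $\psi$.

For (3), differentiate $e^{-isH^\otimes}\Xi e^{isH}\psi$ in $s$ and use (2) with $Y=T^{00}[1]$. This gives the first identity. It shows that the compression can be ignored in the doubled theory too. The same argument applies to $e^{is\xi\cdot A}$, by Lemma~\ref{lem:symbol}(3).
\end{proof}

\section{Scattering in a half-space cone}\label{sec:separate}

We prove Theorem~\ref{thm:separate} in this section, with the notation of Section~\ref{sec:measure}. Fix $l\in\{1,\dots,k\}$, and put $G=\partial_lF_\epsilon$ and $\Theta_l=\Theta_G$. Then \eqref{eq:Theta} holds with $c=0$, and
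\begin{equation}\label{eq:partition}
\sum_l\Theta_l=1+O(t^{-1}).
\end{equation}
By \eqref{eq:wall} and Lemma~\ref{lem:symbol}(2), the range of $\Theta_l$ is $1$-empty on $\{|y-b_l|\leq r\}$.

Take $O_1=\{y\leq b_l-r/4\}$ and $O_2=\{y\geq b_l+r/4\}$, with $j_1,j_2$ smooth functions of $y$. Let $g\geq0$ be a smooth function of $y$, equal to one for $|y-b_l|\leq r/2$ and supported in $\{|y-b_l|<r\}$. Put $\Pi=\Pi[g]$. Its range is $2$-empty on $Z$. Since $T^{00}[g]\Theta_l=O(t^{-1})$, we also have $\Pi\Theta_l=\Theta_l+O(t^{-1})$.

\begin{prop}\label{prop:wave}
For $\psi\in\cH_E$, the limit $\Psi=\lim_{t\to\infty}e^{itH^\otimes}\Xi\Pi\Theta_l\psi_t$ exists in norm and has energy at most $E$.
\end{prop}

\begin{proof}
Put $\mathcal W=\Xi\Pi\Theta_l$. For maps into $\cH\otimes\cH$, let $\bD$ use $H^\otimes$ on the left. We differentiate the three factors in turn.

By Proposition~\ref{prop:split}(2), $(H^\otimes\Xi-\Xi H)\Pi=O(t^{-2})$. The derivatives $\partial_tj_i$ are supported in $Z$, so $(\partial_t\Xi)\Pi=O(t^{-2})$ as well.

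Next, $t\bD T^{00}[g]$ is null and supported in the support of $g$. Duhamel's formula for $\bD\Pi$, Lemma~\ref{lem:symbol}(3) and Lemma~\ref{lem:null} give $(\bD\Pi)\Theta_l=O(t^{-2})$.

Finally, on the support of $G_{ij}$, both $z_i-c_i$ and $z_j-c_j$ are within $2\epsilon$ of the maximum. So this support lies in $\{(F_{2\epsilon})_{ij}>0\}$. We can therefore choose $\zeta_{ij}$ as in Proposition~\ref{prop:kato}, with $G_{ij}=\zeta_{ij}G_{ij}\zeta_{ij}$ on all configurations. Using \eqref{eq:Theta}, \eqref{eq:product} and Proposition~\ref{prop:split}, we obtain
\[
\bD\mathcal W=t^{-1}\sum_{i<j}W^\otimes_{ij}\zeta_{ij}(A^\otimes)\,\Xi\Pi G_{ij}(A)\,\zeta_{ij}(A)W_{ij}+O(t^{-2}).
\]
Pair this with a unit vector of energy at most $E+m$, and use \eqref{eq:kato} in the doubled theory. The increment of the pairing over $[t_1,t_2]$ is at most
\[
C\Big(\sum_{i<j}\int_{t_1}^\infty\|\zeta_{ij}(A)W_{ij}\psi_t\|^2\frac{dt}t\Big)^{1/2}+\frac{C\|\psi\|}{t_1},
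\]
which tends to zero by \eqref{eq:kato}. It remains to note that $f(H^\otimes)\mathcal W=\mathcal Wf(H)+O(t^{-1})$ for $f\in C_c^\infty$, by Proposition~\ref{prop:split}(3) and \eqref{eq:product}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
Let $\psi\in\cH_E$ be orthogonal to $\cH^{\out}$. We first show that
\begin{equation}\label{eq:orth}
\la\phi_t,\Theta_l\psi_t\ra\to0\qquad(\phi\in\cH^{\out}\cap\cH_{E^*}).
\end{equation}
For $b_t^*$ as in \eqref{eq:HR} and a smooth weight $h(x/t)$, the adjoint of \eqref{eq:basic} gives
\[
[T^{0\nu}[h],b_t^*]=\int h(x/t)f(t,x)[P^\nu,K^*](x)\,dx+O(t^{-1}).
\]
Up to $o(1)$, this is again of the form \eqref{eq:HR}. Commuting $T^{0\nu}[h]$ through a product of such operators to the vacuum, we see that $e^{itH}T^{0\nu}[h]\phi_t$ converges to a vector of $\cH^{\out}$. This passes to products, hence to $e^{i\xi\cdot A}$ and to $\Theta_l^*$. So \eqref{eq:orth} holds.

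Let $\Psi'$ be the component in $\Omega^\perp\otimes\Omega^\perp$ of the vector $\Psi$ from Proposition~\ref{prop:wave}. It lies in $\cH_{E-m}\otimes\cH_{E-m}\subset\cH^{\out}\otimes\cH^{\out}$. We test it against $\phi_1\otimes\phi_2$, where each $\phi_i$ is the limit of a nonempty product of operators \eqref{eq:HR}. By linearity and density, we may assume that each velocity support in $\phi_i$ lies in the interior of $O_i/t$ or is disjoint from $O_i/t$.

Apply Proposition~\ref{prop:split}(2) to the operators $b_t$, one at a time, and then apply part (1). If some velocity support in $\phi_i$ misses $O_i/t$, we get $\la\phi_1\otimes\phi_2,\Psi\ra=0$. Otherwise all the velocity supports are disjoint, so the combined product defines $\phi\in\cH^{\out}$. In this case
\[
\la\phi_1\otimes\phi_2,\Psi\ra=\lim\la\phi_t,\Theta_l\psi_t\ra=0
\]
by \eqref{eq:orth}. Therefore $\Psi'=0$.

Now let $g_1,g_2$ be bounded continuous functions of $x/t$, supported on opposite sides of a slab centred at $y=b_0$. For large $\kappa$, we have $\operatorname{supp}g_i\subset O_i$ for every $l$, after ordering them suitably. By Proposition~\ref{prop:split}(2),
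\[
\Xi\,T^{00}[g_1]T^{00}[g_2]\Pi\Theta_l\psi_t=(T^{00}[g_1]\otimes T^{00}[g_2])\,e^{-itH^\otimes}\Psi+o(1)=o(1),
\]
because $T^{00}\Omega=0$ and $\Psi'=0$. Remove $\Xi$ by Proposition~\ref{prop:split}(1), and sum over $l$ using \eqref{eq:partition}. We obtain $\mu(g_1)\mu(g_2)\psi=0$.
\end{proof}

\section{Single clusters and the proof of Theorem~\ref{thm:single}}\label{sec:single}

The total stress of a free particle of energy-momentum $p$ is $\ell(p)=|\mathbf p|^2/p^0$. We will show that a single cluster has this value on average, that no state has less, and that equality is possible only for countably many masses.

Put $V=\sum_jT^{jj}[1]$ and $V_\tau=\tau^{-1}\int_0^\tau V^s\,ds$. Let $\Sigma$ be the spectrum of $P$ on $\Omega^\perp$. For $p\in\Sigma$, define
\[
\rho(p)=\lim_{\delta\to0}\inf\{\la\psi,V\psi\ra:\|\psi\|=1,\ \psi\text{ has energy-momentum within }\delta\text{ of }p\}.
\]
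This function is locally bounded and lower semicontinuous. A sequence $\psi_n$ realizing it, with $\delta\to0$, will be called \emph{minimizing}. For every continuous $\varrho<\rho$, we have
\begin{equation}\label{eq:mourre}
\la\psi,V_\tau\psi\ra\geq\la\psi,\varrho(P)\psi\ra-C_\varrho\tau^{-1}\|\psi\|^2\qquad(\psi\in\cH_{E^*},\ \psi\perp\Omega).
\end{equation}
Indeed, this holds without error for vectors with energy-momentum in a small ball. We patch with a partition of unity $\sum f_i(P)^2=1$, using $[\bP,V_\tau]=0$ and $[H,V_\tau]=O(\tau^{-1})$.

\begin{lem}\label{lem:positive}
We have $\rho\geq\ell$ on $\Sigma$.
\end{lem}

\begin{proof}
Fix $p$, take $E>p^0$, and put $v=\mathbf p/p^0$. For a coordinate $j$, let $S=T^{jj}-2v_jT^{0j}+v_j^2T^{00}$ and $y=(x_j-v_jt)/L$. We use a periodic version of Section~\ref{sec:measure}.

Let $q$ be $1$-periodic with $q(s)=s(1-s)/2$ on $[0,1]$, so that $q''=-1+\sum_n\delta_n$. Lemma~\ref{lem:select} applies to $u(b)=\int q(y-b)\,d\sigma$, with $\kappa=E^*$. Take a fine net $b_i$ in $[0,1]$, let $h_i$ be $q(y-b_i)$ slightly smoothed at its corners, and put $c_i=0$. Then \eqref{eq:wall} holds modulo $1$, and $h_i''+1$ is supported in the $i$-th wall.

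With $W_i=(T^{0j}-v_jT^{00})[h_i']$, we have $L\bD A_i=W_i$ and $L\bD W_i=S[h_i'']$. Let $F=F_\epsilon$. The computation leading to \eqref{eq:Theta} gives
\[
L\bD\sum_i\partial_iF(A)W_i=\sum_{i<i'}W_{ii'}F_{ii'}(A)W_{ii'}-S[1]+O(L^{-1}).
\]
Average over $0\leq t\leq\tau$ and use \eqref{eq:garding}. The time average of $S[1]$ is at least $-CL^{-\gamma}-CL/\tau$ on $\cH_E$.

A minimizing sequence is asymptotically stationary. Letting $n$, $\tau$ and $L$ tend to infinity in this order gives $\liminf\la\psi_n,S[1]\psi_n\ra\geq0$. The sum of these expectations over $j$ tends to $\rho(p)-\ell(p)$.
\end{proof}

Next we show that a minimizing sequence must break up unless it comes from a particle.

\begin{lem}\label{lem:tight}
Suppose that the mass of $p\in\Sigma$ is not an eigenvalue of $M$, and let $\psi_n$ be minimizing. For every $R$, the restriction of $\cJ\psi_n$ to tuples of diameter at most $R$ tends to zero.
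\end{lem}

\begin{proof}
By dominated convergence in the relative positions, it suffices to show that $\int|\la\Omega,X(x)\psi_n\ra|^2dx\to0$ for a fixed absorbing field polynomial $X$. The vector $\phi=X^*\Omega\in\Omega^\perp$ has bounded energy and is smooth for the Poincar\'e group. Let $I$ be an open interval around the mass of $p$, and let $\gamma_I$ be the spectral measure of $\bP$ in $\mathbf 1_I(M)\phi$.

Let $N_j$ generate the boosts, and put $Q_j=\frac12(H^{-1}N_j+N_jH^{-1})$. The $Q_j$ commute with $M$ and preserve smooth vectors of bounded energy in $\Omega^\perp$. They satisfy $[Q_j,f(\bP)]=\pm i\partial_jf(\bP)$. Hence the derivatives of $\gamma_I$ of order at most $d+1$ are measures, of total variation at most
\[
C\sum_{l\leq d+1}\ \sum_{j_1,\dots,j_l}\|\mathbf 1_I(M)Q_{j_1}\cdots Q_{j_l}\phi\|^2 .
\]
This tends to zero as $I$ shrinks. By Sobolev embedding, so does $\|\gamma_I\|_{L^\infty}$. For large $n$ we have $\psi_n=\mathbf 1_I(M)\psi_n$, and Plancherel's theorem bounds our integral by $(2\pi)^d\|\gamma_I\|_{L^\infty}$.
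\end{proof}

\begin{prop}\label{prop:thresholds}
If $\rho(p)=\ell(p)$, then the mass of $p$ is a finite sum of eigenvalues of $M$.
\end{prop}

\begin{proof}
We induct on $p^0$ in steps of $m$, and may assume that the mass of $p$ is not itself an eigenvalue. Take $E>p^0$ and a minimizing sequence $\psi_n$. By Lemma~\ref{lem:positive} and \eqref{eq:mourre}, $V_\tau-\ell(P)$ is bounded below by $-o(1)$ as $\tau\to\infty$. It is also uniformly bounded on $\cH_{E^*}$, and its expectation in $\psi_n$ tends to zero. Therefore
\begin{equation}\label{eq:weakeigen}
\lim_{\tau\to\infty}\limsup_{n\to\infty}\|(V_\tau-\ell(p))\psi_n\|=0 .
\end{equation}

Let $\psi=\psi_{n(L)}$, where $n(L)\to\infty$ sufficiently fast. By Lemma~\ref{lem:tight} and \eqref{eq:frame}, there is a coordinate $j$ for which a fixed fraction of $\|\cJ\psi\|^2$ comes from tuples with two points whose $j$-th coordinates differ by at least $10L$. Put
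\[
c(x)=\cos2\pi(\lambda x_j/L+\theta),
\]
with $(\lambda,\theta)$ uniformly distributed in $[1,2]\times[0,1]$. For such a tuple, $c$ takes both signs with probability at least $1/3$. For a small fixed $\eta$, all its points satisfy $|c|\geq3\eta$ with probability at least $5/6$. We fix $(\lambda,\theta)$ so that both events occur on a fixed fraction of $\|\cJ\psi\|^2$.

Take $O_1=\{c\geq\eta\}$ and $O_2=\{c\leq-\eta\}$. Let $g\geq0$ be a weight equal to one on $\{|c|\leq2\eta\}$ and supported in $\{|c|<3\eta\}$. Let $\Psi$ be the component of $\Xi\Pi[g]\psi$ in $\Omega^\perp\otimes\Omega^\perp$. By Lemma~\ref{lem:symbol}(1) and Proposition~\ref{prop:split}(1), $\|\Psi\|$ is bounded below as $L\to\infty$. By \eqref{eq:product} and Proposition~\ref{prop:split}(2), $(P^\otimes-p)\Psi\to0$.

For fixed $\tau$, the operator $V_\tau$ is null. Applying \eqref{eq:basic} to its density gives $[V_\tau,T^{00}[g]]=O(\tau^{-1})+O_\tau(L^{-1})$, and the same holds for $[V_\tau,\Pi[g]]$. Hence \eqref{eq:weakeigen} and Proposition~\ref{prop:split}(2) yield
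\[
\lim_{\tau\to\infty}\limsup_{L\to\infty}\|(V_\tau^\otimes-\ell(p))\Psi\|=0 .
\]
Now apply \eqref{eq:mourre} in each factor. For every continuous $\varrho<\rho$, there are $p_1,p_2\in\Sigma$ with $p_1+p_2=p$ and $\varrho(p_1)+\varrho(p_2)\leq\ell(p)$. Let $\varrho$ increase to $\rho$. By compactness, we find such a decomposition with
\[
\ell(p)\leq\ell(p_1)+\ell(p_2)\leq\rho(p_1)+\rho(p_2)\leq\ell(p).
\]
The first inequality is Cauchy--Schwarz, and the second is Lemma~\ref{lem:positive}. Equality shows that $\rho(p_i)=\ell(p_i)$ and that $p_1,p_2$ are parallel. Their masses therefore add up to that of $p$. Since $p_i^0\leq p^0-m$, the induction hypothesis applies to both.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:single}]
Let $\psi\perp\Omega$ be a single cluster. By Theorem~\ref{thm:measure}, almost every measure in the joint spectral decomposition of $\psi$ is a single atom. Its weight is $H$ and its position is $\bP/H$. Thus $\mu(q)\psi=\ell(P)\psi$ if $q\in C_c^\infty(\R^d)$ equals $|y|^2$ on the ball of radius $2$.

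Conservation of $T$ and \eqref{eq:speed} give
\[
\frac{d^2}{dt^2}\la\psi_t,t^2T^{00}[q(\cdot/t)]\psi_t\ra=2\la\psi_t,V\psi_t\ra+o(1).
\]
Integrating twice, we find
\[
\frac2{t^2}\int_0^t(t-s)\la\psi_s,V\psi_s\ra\,ds\to\la\psi,\ell(P)\psi\ra .
\]
The limit is unchanged if $V$ is replaced by $V_\tau$. Use \eqref{eq:mourre}, let $\tau\to\infty$, and let $\varrho$ increase to $\rho$. We obtain $\la\psi,(\rho-\ell)(P)\psi\ra\leq0$.

By Lemma~\ref{lem:positive}, the spectral measure of $\psi$ is carried by $\{\rho=\ell\}$. By Proposition~\ref{prop:thresholds} and the separability of $\cH$, only countably many masses occur in this set. So the spectral measure of $M$ in $\psi$ is pure point.
\end{proof}

\end{document}
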